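# Sums of few divisors of n!: a problem of Erdős

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h(N)$ be the least $k$ such that every positive integer up to $N$ is a sum of at most $k$ distinct divisors of $N$. Erdős asked whether $h(n!)<n^{o(1)}$, or even $h(n!)<(\log n)^{O(1)}$. We prove that $h(n!)\ll(\log n)^2\log\log n$, and the exponent 2 is optimal. We also show that the minimal order of $h(N)$ is $\log\log N\,\log\log\log N$, up to a constant factor.

## 1. Introduction

An integer $N$ is *practical* if $h(N)$ is finite. Equivalently, every fraction $m/N\in(0,1]$ is then a sum of at most $h(N)$ distinct unit fractions with denominators dividing $N$. Erdős [5] used the bound $h(n!)\le n$ in his work on Egyptian fractions. He asked the following questions (see [6] and [1, Problem 18]).

* **(a)** Is $h(n!)<n^{o(1)}$? Is it even true that $h(n!)<(\log n)^{O(1)}$?
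* **(b)** Are there infinitely many $N$ with $h(N)<(\log\log N)^{O(1)}$?

### Previous results

For (a), the method of Tenenbaum and Yokota [11] gives $h(n!)\ll_\eta n/(\log n)^{1/2-\eta}$. The best bound I know of in the literature is from September 2026 [13]:
$$h(n!)\le(2\log 2+o(1))\frac{n}{\log n}.$$

For (b), Vose [12] found infinitely many $N$ with $h(N)\ll\sqrt{\log N}$. An AI-generated construction from 2026, reported by Bloom and van Doorn [2, §2], reduces the number of summands to $O((\log\log N)^2)$ for specially built $N$.

OpenAI recently proved that every $a/b\in(0,1)$ is a sum of $O(\log\log b)$ distinct unit fractions; see [2]. That proof allows arbitrary extra factors in the denominators, so it does not bound $h$.

### New results

**Theorem 1.** For all large $n$,
$$(\log n)^2\ll h(n!)\ll(\log n)^2\log\log n .$$
In particular, $h(n!)=(\log n)^{2+o(1)}$.

This answers both parts of (a), with the optimal exponent. The lower bound is a routine count. I do not know whether the factor $\log\log n$ can be removed.

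**Theorem 2.** As $N$ runs through the practical numbers,
$$1\le\liminf_{N\to\infty}\frac{h(N)}{\log\log N\,\log\log\log N}<\infty .$$

This improves the bound $(\log\log N)^2$ and determines the correct order in (b). The growth of $h(N)/\log\log N$ is also the subject of the preprint [14]. I could not consult its full text, so I claim no priority for the lower bound in Theorem 2.

### Method

Our method loosely resembles the central step of Elsholtz's paper on odd Egyptian fractions [4, Lemma 2.5], which builds on Konyagin [9]. One works with a denominator that has very many divisors and treats a divisor as a free parameter. Imposing a congruence condition on that divisor uses up only part of the supply.

Elsholtz needs one fixed modulus. We work with many moduli at once, measuring the remaining supply by entropy. His identities for $P^t-1$ are not needed. The main new step is Lemma 3, which orders the moduli and brings in new divisors so that a fixed proportion of their total entropy goes into solving congruences.

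Several other tools are borrowed. Lemma 4 is a form of the leftover hash lemma [7]. Using one hash on successive blocks is familiar from the theory of block sources, which goes back to [3]. The coupling in Proposition 5 follows Marton [10]. The random dilations in Lemma 7 follow Kaufman [8].

**Notation.** Logarithms are natural, and implied constants are absolute. $H$ denotes Shannon entropy. The *distance* between two probability laws is their total variation distance. In §§2–5, $y$ is a sufficiently large integer and $\ell=\log y$. The only fact used about the distribution of primes is the prime number theorem.

## 2. Solving many congruences with few terms

Throughout this section:

* $\mathcal P$ is a set of $2k$ primes in $(y/2,y]$, where $k\ge1$;
* $A$ is a set of at least two integers in $[1,(y/2)^k]$;
* $a$ is a uniformly random element of $A$.

By the Chinese remainder theorem, $a$ is determined by its residues modulo any $k$ primes of $\mathcal P$. Empty products equal 1.

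**Lemma 3.** There are distinct $p_1,\dots,p_k\in\mathcal P$ and starting times $s_1,\dots,s_r\in\{1,\dots,k\}$, with $r\le 2002\,k\ell/\log|A|$, such that for every $j\le k$,
$$\sum_{i:\,s_i\le j}H\big(a\bmod p_j\ \big|\ a\bmod p_{s_i}p_{s_i+1}\cdots p_{j-1}\big)\ge1000\,\ell. \tag{1}$$

*Proof.* We proceed in stages, beginning with an empty list of starting times. At stage $j$, the primes $p_1,\dots,p_{j-1}$ have been chosen and all listed times are at most $j$. Define the *load* of an unused prime $p\in\mathcal P$ to be
$$\sum_iH\big(a\bmod p\ \big|\ a\bmod p_{s_i}\cdots p_{j-1}\big),$$
summed over the current list. We keep every load at most $1001\ell$.

While all loads are below $1000\ell$, append a new starting time equal to $j$. This raises the load of each unused $p$ by $H(a\bmod p)\le\ell$, so the bound is preserved. At least $k$ primes are unused and together they determine $a$. Hence one of them has $H(a\bmod p)>0$, and after finitely many additions some load is at least $1000\ell$.

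Let $p_j$ be an unused prime with load at least $1000\ell$, and pass to stage $j+1$. This only adds conditioning, so no load increases.

Stop once $p_k$ is chosen. For each $j$, the left side of (1) lies in $[1000\ell,1001\ell]$. The $k$ unused primes have final loads at most $1001\ell$, and they determine $a$. For each $i$, the chain rule and subadditivity therefore give
$$\log|A|\le\sum_{j=s_i}^kH\big(a\bmod p_j\mid a\bmod p_{s_i}\cdots p_{j-1}\big)+\sum_{p\text{ unused}}H\big(a\bmod p\mid a\bmod p_{s_i}\cdots p_k\big).$$
Summing over $i$ gives $r\log|A|\le2k\cdot1001\ell$. ∎

**Lemma 4.** Let $p\le y$ be prime, let $t\le y^2$, and let $c_1,\dots,c_t\in\mathbb F_p^\times$. Let $(B_i,F_i)$, $1\le i\le t$, be independent pairs of finitely valued random variables with $B_i\in\mathbb F_p$ and
$$\sum_iH(B_i\mid F_i)\ge1000\ell.$$
For $\rho\in\{1,\dots,100y\}^t$, consider the conditional law of $\sum_i c_i\rho_iB_i$ given $F=(F_1,\dots,F_t)$. Let $\Delta(\rho)$ be its expected distance from the uniform law on $\mathbb F_p$. Then the average of $\Delta(\rho)$ over $\rho$ is at most $1/10$.

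*Proof.* Let $I_i=-\log\mathbb P(B_i\mid F_i)$, evaluated at the realised values, and put $J_i=\min(I_i,3\ell)$. Since $\mathbb P(I_i>u)\le pe^{-u}$, we have $\mathbb E(I_i-J_i)\le y^{-2}$. Hence
$$\mu:=\mathbb E\sum_i J_i\ge1000\ell-1\ge600\ell .$$
By independence, $\operatorname{Var}\sum_i J_i\le3\ell\mu$. Chebyshev's inequality gives
$$\mathbb P\Big(\sum_i J_i<\mu/2\Big)\le12\ell/\mu\le1/50.$$
So, with probability at least $49/50$, the vector $B=(B_i)$ satisfies $\mathbb P(B\mid F)=e^{-\sum I_i}\le y^{-2}$.

Fix a value of $F$. Let $\nu$ be the conditional law of $B$ restricted to its atoms of mass at most $y^{-2}$, and let $\theta$ be the total mass of $\nu$. We have just shown that $\mathbb E_F(1-\theta)\le1/50$.

Let $\nu_\rho$ be the image of $\nu$ under $b\mapsto\sum c_i\rho_ib_i$. Two distinct vectors have the same image for at most a proportion $1/p+1/(100y)$ of all $\rho$. To see this, choose a coordinate where they differ and fix all other coordinates of $\rho$. Therefore
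$$\mathbb E_\rho\sum_{z\in\mathbb F_p}\Big(\nu_\rho(z)-\frac\theta p\Big)^2=\mathbb E_\rho\sum_z\nu_\rho(z)^2-\frac{\theta^2}p\le\frac1{y^2}+\frac1{100y}.$$
By Cauchy–Schwarz,
$$\mathbb E_\rho\sum_z|\nu_\rho(z)-\theta/p|\le(1/y+1/100)^{1/2}\le0.15.$$
Restoring the omitted mass, the average distance from uniform is at most $0.075+(1-\theta)$. Averaging over $F$ gives at most $0.095$. ∎

**Proposition 5.** For every integer $m$ there is an integer $Y$ with the following properties.

1. $m-Y$ is divisible by at least $4k/5$ primes of $\mathcal P$.
2. $Y$ is a sum of at most $4004\,k\ell/\log|A|$ terms $Q\rho a$. In each term, $Q$ is a product of fewer than $k$ distinct primes of $\mathcal P$, $\rho$ is an integer in $[1,100y]$, and $a\in A$.

*Proof.* Take $p_j$ and $s_i$ from Lemma 3, and note that $r\le y^2$. Let $a_1,\dots,a_r$ be independent and uniform on $A$. For $\rho\in\{1,\dots,100y\}^r$, put
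$$Q_i=p_1\cdots p_{s_i-1},\qquad Z=\sum_{i=1}^rQ_i\rho_ia_i,\qquad \mathbf B_j=(a_i\bmod p_j)_{i:\,s_i\le j}.$$
The prime $p_j$ divides $Q_i$ exactly when $s_i>j$. So $Z\bmod p_j$ is a function of $\mathbf B_j$.

The history $(\mathbf B_1,\dots,\mathbf B_{j-1})$ carries the same information as the variables $F_i=a_i\bmod p_{s_i}\cdots p_{j-1}$ with $s_i\le j$. Let $\varepsilon_j$ be the distance from uniform of the law of $Z\bmod p_j$ given this history. By (1) and Lemma 4 with $c_i=Q_i$, the average of $\mathbb E\varepsilon_j$ over $\rho$ is at most $1/10$. We can therefore fix one $\rho$ with
$$\sum_{j=1}^k\mathbb E\varepsilon_j\le k/10 .$$

We now construct two coupled copies $(\mathbf B_j)$ and $(\mathbf B_j')$ of this process, one step at a time. Suppose both histories up to $j-1$ are given. The conditional laws of $Z\bmod p_j$ and $(m-Z')\bmod p_j$, each given its own history, are within $\varepsilon_j$ and $\varepsilon'_j$ of uniform. Couple these two residues so that they differ with probability at most $\varepsilon_j+\varepsilon_j'$. Then sample each of $\mathbf B_j$ and $\mathbf B_j'$ from its conditional law given its own history and its own residue.

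Each copy has the original law. So the expected number of $j$ with $Z+Z'\not\equiv m\pmod{p_j}$ is at most $k/5$. Choose an outcome of positive probability with at most $k/5$ such $j$. Its two histories are realised by tuples $(a_i),(a_i')\in A^r$. Take $Y=\sum_iQ_i\rho_ia_i+\sum_iQ_i\rho_ia_i'$. ∎

## 3. Exact representations

Put
$$W_y=2^y\,\operatorname{lcm}(1,2,\dots,100y)^2 .$$
By the prime number theorem, $\log W_y\le300y$.

**Proposition 6.** Every integer $0\le m\le e^{y/10}$ is a sum of $O(\ell\log\ell)$ distinct divisors of $W_y$.

*Proof.* Each of the intervals $[1,y/2]$ and $(y/2,y]$ contains at least $y/(3\ell)$ primes. We construct nonnegative integers $m_0=m,m_1,\dots$ with $m_{t+1}\le m_t^{3/4}$, and stop at the first $T$ with $m_T<y^{100}$.

*One round.* Suppose $m_t\ge y^{100}$. Put $L=\log m_t$ and $k=\lfloor L/(3\ell)\rfloor$. Then
$$L\le(3/4)^t\,y/10,\qquad k\ge33,\qquad k\ge0.32L/\ell .$$
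Choose a set $\mathcal P_t$ of $2k$ primes in $(y/2,y]$, disjoint from all earlier sets. This is possible because the total number of primes required is at most
$$\frac2{3\ell}\sum_{t\ge0}(3/4)^t\frac y{10}=\frac{4y}{15\ell}<\frac y{3\ell}.$$

Let $A$ be the set of products of $k$ distinct primes not exceeding $y/2$. Then
$$|A|=\binom{\pi(y/2)}k\ge\Big(\frac{\pi(y/2)}k\Big)^k\ge(y/L)^k.$$
Apply Proposition 5 to $m_t$. It gives a sum $Y_t$ whose number of terms is at most
$$\frac{4004\,\ell}{\log(y/L)}\ll\frac{\ell}{t+1}. \tag{2}$$
It also gives a product $q_t$ of at least $4k/5$ distinct primes of $\mathcal P_t$ with $q_t\mid m_t-Y_t$.

Each term of $Y_t$ is at most $y^{k-1}\cdot100y\cdot(y/2)^k\le y^{2k}$. Hence $Y_t\le y^{3k}\le m_t$. Also
$$\log q_t\ge0.8\cdot0.32\,(L/\ell)\log(y/2)\ge L/4 .$$
So $m_{t+1}=(m_t-Y_t)/q_t$ is an integer in $[0,m_t^{3/4}]$, as required.

*Counting terms.* There are $T\ll\ell$ rounds, and
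$$m=\sum_{t<T}q_0\cdots q_{t-1}Y_t+q_0\cdots q_{T-1}m_T .$$
Expand each $Y_t$ into its terms, and write $m_T$ in binary with $O(\ell)$ terms. By (2), the total number of terms is $O(\ell\log\ell)$.

*Divisibility and distinctness.* The sets $\mathcal P_t$ are disjoint and contain no prime up to $y/2$. So each term is a product of distinct primes up to $y$, multiplied either by an integer $\rho\le100y$ or by a power of 2. Its odd part therefore divides $W_y$.

Whenever two terms are equal, replace them by their sum. This reduces the number of terms and creates no new odd parts. Eventually all terms are distinct. Each is at most $m<2^y$, so each divides $W_y$. ∎

## 4. Proof of Theorem 1

**Upper bound.** Consider a chain $1=R_0\mid R_1\mid\dots\mid R_J=N$. Say that the $j$th link has *cost* at most $T_j$ if every integer $0\le d<R_j/R_{j-1}$ is a sum of at most $T_j$ distinct divisors of $R_j$. For $N>1$ we then have
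$$h(N)\le\sum_jT_j. \tag{3}$$
Indeed, each $m<N$ has a mixed-radix expansion $m=\sum_jd_jN/R_j$ with $0\le d_j<R_j/R_{j-1}$. Expanding $d_j$ gives distinct divisors of $N$ in $[N/R_j,N/R_{j-1})$. These intervals are disjoint, which proves (3).

Fix a sufficiently large power of two $y_0$. Let $y_*$ be the largest power of two not exceeding $n/202$. Since $W_y$ divides $(2y)!\,((100y)!)^2$, which divides $(202y)!$, we have a chain
$$1\mid W_{y_0}\mid W_{2y_0}\mid W_{4y_0}\mid\dots\mid W_{y_*}\mid n!\,.$$
We refine it as follows.

*From $1$ to $W_{y_0}$.* Pass through the numbers $\operatorname{lcm}(1,\dots,x)$ for $x\le100y_0$. Then multiply in the remaining prime factors one at a time. In each link, every nonzero digit $d$ is itself a divisor of $R_j$. The total cost is $O(1)$.

*The remaining links.* Let $G$ be an integer whose prime factors are all at most $e^{y/20}$. Then $G$ is a product of at most $1+20(\log G)/y$ factors, each at most $e^{y/10}$. To see this, collect primes into one factor until it exceeds $e^{y/20}$, and then begin a new factor.

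Apply this to $G=W_{2y}/W_y$. It splits the link $W_y\mid W_{2y}$ into $O(1)$ links. With $y=y_*$ and $G=n!/W_{y_*}$, it splits the last link into $O(\log n)$ links.

Each new link has ratio at most $e^{y/10}$ and satisfies $W_y\mid R_j$, for the relevant $y\le n$. By Proposition 6, it costs $O(\log n\log\log n)$. There are $O(\log n)$ links in all, so (3) gives $h(n!)\ll(\log n)^2\log\log n$.

**Lower bound.** Let $\tau$ be the divisor function. Counting sets of divisors gives $(\tau(n!)+1)^{h(n!)}\ge n!$. The exponent of $p$ in $n!$ is at most $2n/p$, so
$$\log\tau(n!)\le\sum_{p\le n}\log(1+2n/p)\le\sum_{p\le n}\sqrt{2n/p}\ll\frac n{\log n}.$$
Since $\log n!\gg n\log n$, we obtain $h(n!)\gg(\log n)^2$. ∎

## 5. The upper bound in Theorem 2

The chain in §4 spends $\asymp\log n$ links on the leading digits of $m/N$. When we are free to choose $N$, the following lemma handles those digits more cheaply.

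**Lemma 7.** Let $1\le k\le y$ and $16\le g\le y$ be integers. There is a set $X$ of integers in $[1,y^{7k}]$, with $\log\operatorname{lcm}(X)\ll gk\ell$, that has the following property. For every real $\theta>0$ there is a sum $\sigma$ of at most 93 numbers $2^s/x$, with $s\in\mathbb Z$ and $x\in X\cup\{1,\dots,y\}$, such that
$$0\le\theta-\sigma\le g^{-k/4}\theta .$$

*Proof.* Given $\alpha>0$, choose $s$ with $y/2<2^s/\alpha\le y$ and put $x=\lceil2^s/\alpha\rceil\le y$. Then $0\le\alpha-2^s/x\le2\alpha/y$. We call this a *greedy step*.

Put $t_0=\lfloor k\log g/(4\ell)\rfloor\le k/4$. If $t_0=0$, then $g^{k/4}<y$, and two greedy steps suffice with $X=\{1\}$. So assume $t_0\ge1$, and put $K=y^{5t_0}$.

*Step 1: random products are well spread.* Split $[y^4,2y^4]$ into $y$ equal intervals. One of them, say $[V,V+y^3]$, contains at least $y^2$ primes. Choose $u_{j,i}$, for $j\le k$ and $i\le g$, independently and uniformly from these primes. For $I\in\{1,\dots,g\}^k$ put
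$$x_I=\prod_{j\le k}u_{j,I_j},\qquad b_I=V^k/x_I\in[1/e,1].$$

Let $I,I'$ be independent and uniform, and let $1\le t\le t_0$. The probability that $I$ and $I'$ differ in fewer than $t$ places is at most $2^kg^{-k/2}\le g^{-k/4}\le y^{-t}$.

Otherwise, select $t$ places where they differ. Condition on all the primes except the $u_{j,I_j}$ at those places. This fixes $b_{I'}$. The product of the $t$ free primes is at most $(2y^4)^t$. So different values of this product give values of $b_I$ that differ by at least $e^{-1}(2y^4)^{-t}>2y^{-5t}$. Any one value of the product has probability at most $t!/y^{2t}\le y^{-t}$.

Thus $\mathbb P(|b_I-b_{I'}|\le y^{-5t})\le2y^{-t}$, and this holds trivially for $t=0$. It follows that
$$\mathbb P\big(|b_I-b_{I'}|\le1/z\big)\le2y\,z^{-1/5}\qquad(1\le z\le K). \tag{4}$$

*Step 2: random dilations.* Let $\lambda$ be uniform on $[1,2]$, independently of everything else. Given $\lambda$ and the primes, let $\mu$ be the law of $\lambda b_I$. We have $|\mathbb E e^{2\pi i\lambda u}|\le\min(1,1/|u|)$. Using (4) with $z=|\xi|^{1/2}$, we get
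$$\mathbb E|\widehat\mu(\xi)|^2\le2y|\xi|^{-1/10}+|\xi|^{-1/2}\le3y|\xi|^{-1/10}\qquad(1\le|\xi|\le K).$$

Take 60 independent copies of $\mu$, each with its own primes and its own $\lambda$. Let $\nu$ be their convolution. Then $\mathbb E|\widehat\nu(\xi)|\le(3y)^{30}|\xi|^{-3}$ in the same range. We can therefore fix the primes and dilations so that
$$\int_{-K}^K|\xi|\,|\widehat\nu(\xi)|\,d\xi\le y^{31}. \tag{5}$$

*Step 3: the support of $\nu$ is dense in an interval.* Let $\varphi$ be the convolution of $\nu$ with the Fejér kernel $\sin^2(\pi Kx)/(\pi^2Kx^2)$. This kernel has mass 1, and its Fourier transform is supported in $[-K,K]$. By (5), $|\varphi'|\le2\pi y^{31}$.

Since $\nu$ is supported in $[0,120]$, the function $\varphi$ has mass at least $1/2$ on $[-1,121]$. So $\varphi(z_0)\ge1/244$ for some $z_0\in[-1,121]$. Hence $\varphi\ge1/500$ on $\mathcal I=[z_0,z_0+y^{-32}]$.

At distance more than $10K^{-1/2}$ from the support of $\nu$, we have $\varphi\le1/(100\pi^2)<1/500$. So every point of $\mathcal I$ lies within $10K^{-1/2}$ of that support.

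Choose $s$ with $K\le2^s<2K$. Replace each of the 60 dilations $\lambda$ by $2^s/\rho$, where $\rho=\lceil2^s/\lambda\rceil$. This changes it by at most $4/K$.

It remains to absorb the factor $V^k$ in $b_I$. Write $V^k=2^e\kappa$ with $1\le\kappa<2$, and replace $\kappa$ by $2^s/\rho_0$, where $\rho_0=\lceil2^s/\kappa\rceil$. This changes $V^k$ by a relative amount at most $4/K$.

Let $X$ consist of the numbers $\rho_0\rho x_I$ from all 60 copies. The total rounding error is $O(1/K)$. So every point of $\mathcal I$ lies within $11K^{-1/2}$ of a sum of 60 numbers $2^{s'}/x$ with $x\in X$. Since $K\le y^{5k/4}$, every element of $X$ is at most $4K^2(2y^4)^k\le y^{7k}$. Also $\log\operatorname{lcm}(X)\ll gk\ell$.

*Step 4: an arbitrary target.* After scaling by a power of 2, assume $128\le\theta<256$. Apply at most 33 greedy steps to the positive number $\theta-z_0-11K^{-1/2}$. This leaves a remainder in $[0,y^{-32}]$. So the sum $\sigma_1$ of the greedy terms satisfies $\theta-11K^{-1/2}-\sigma_1\in\mathcal I$.

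Adding the 60 terms from Step 3 gives a sum $\sigma$ with
$$0\le\theta-\sigma\le22K^{-1/2}\le\theta K^{-1/2}.$$
Finally, $t_0\ge k\log g/(8\ell)$, so $K^{1/2}\ge g^{k/4}$. ∎

**Construction of $N$.** For $1\le j\le J$ put
$$k_j=\lfloor y/(32^j\ell)\rfloor,\qquad g_j=16^j,$$
where $J$ is the largest index with $k_J\ge1$. Then $J\le\ell$, $g_j\le y$, $k_J<32$ and $k_{j-1}\le64k_j$. Let $X_j$ be the set given by Lemma 7 for $(k_j,g_j)$.

Let $N_0$ be the odd part of the least common multiple of $W_y$ and all elements of all the $X_j$. Since $\sum_jg_jk_j\ell\le y$, we have $\log N_0\asymp y$. Let $w$ be least with $2^w\ge N_0^2$, and put $N=2^wN_0$. Then $\log N\asymp y$, so it suffices to prove $h(N)\ll\ell\log\ell$.

**The leading part.** Let $1\le m<N$. We subtract blocks of terms from $m/N$. The first block consists of $O(\ell)$ leading binary digits, and leaves a remainder at most $y^{-7k_J}$.

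While the remainder $\theta$ exceeds $2^{-w}$, take the least $j$ with $\theta\le y^{-7k_j}$ and subtract the block given by Lemma 7 for $X_j$. This either finishes the expansion or raises $\log(1/\theta)$ by at least $jk_j\log2$.

An index $j\ge2$ is used only while $\log(1/\theta)<7k_{j-1}\ell\le448k_j\ell$. So it is used $O(\ell/j)$ times. The index 1 is used $O(w/k_1)=O(\ell)$ times. In total we use $T\ll\ell\log\ell$ terms and leave a remainder at most $2^{-w}$.

Let $\theta_\beta$ be the remainder just before block $\beta$. Every term of that block has the form $2^s/x$, where $x\le1/\theta_\beta$ and the odd part of $x$ divides $N_0$. In the first block we take $x=1$.

Whenever two terms are equal, merge them and assign the result to the earlier of their blocks. A term assigned to block $\beta$ keeps the stated form. It is a sum of original terms from block $\beta$ or later, so it is at most $\theta_\beta\le1/x$. Hence $s\le0$. We end with distinct unit fractions whose denominators have odd part dividing $N_0$.

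**The remainder.** Let $R$ denote the larger of $2^{-w}$ and the current remainder. While the smallest term is at most $R$, delete it and add it to the remainder. Each deletion at most doubles $R$, so at the end $R\le2^{T-w}$.

The surviving fractions exceed $2^{-w}$, so their denominators divide $N$. Multiplying by $N$, we have written $m$ as a sum of at most $T$ distinct divisors of $N$ plus an integer $m'$. This $m'$ is smaller than each of those divisors, and
$$0\le m'\le2^TN_0\le N_0^2\le2^w .$$

Write $m'$ in base $2^{\lfloor y/10\rfloor}$. It has $O(1)$ digits, and we expand each by Proposition 6. This gives $O(\ell\log\ell)$ distinct summands. Each is at most $m'\le2^w$ and has odd part dividing $N_0$, so it divides $N$. Each is also smaller than all the earlier divisors.

Hence $h(N)\ll\ell\log\ell\ll\log\log N\,\log\log\log N$. Letting $y\to\infty$ gives infinitely many such $N$. ∎

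## 6. The lower bound in Theorem 2

Let $N$ be large and practical. In this section put $S=\log N$, $\ell=\log S$ and $h=h(N)$. We may assume $h\le\ell^2$.

**There are few small divisors.** Let $L\in[\sqrt S,S/e]$. Put $v=\log(S/L)\in[1,\ell/2]$ and $\alpha=v/\ell$. Since $N$ has at most $\pi(2S)$ distinct prime factors, Rankin's trick gives
$$\log\#\{x\mid N:\ x\le e^L\}\le\alpha L+\log\sum_{x\mid N}x^{-\alpha}\le\alpha L+\sum_{p\le2S}\frac1{p^\alpha-1}.$$
The primes $p\le S^{1/4}$ contribute $O(S^{1/4}\ell)=O(L/\ell)$. The other primes have $p^\alpha\ge e^{1/4}$, so they contribute
$$\ll\sum_{p\le2S}p^{-\alpha}\le(2S)^{1/2-\alpha}\sum_{p\le2S}p^{-1/2}\ll S^{1-\alpha}/\ell=L/\ell.$$
Thus, for an absolute constant $C\ge1$,
$$\log\#\{x\mid N:\ x\le e^L\}\le f(L):=\frac{L\,(\log(S/L)+C)}{\ell}. \tag{6}$$
The function $f$ is increasing on $[\sqrt S,S/e]$.

**A numerator that is hard at every scale.** For $x\mid N$, let $\operatorname{rk}(x)$ be the number of divisors of $N$ not exceeding $x$. The number of tuples of at most $h$ divisors with $\prod_i\operatorname{rk}(x_i)\le U$ is at most
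$$U\Big(1+\sum_{j\le\tau(N)}\frac1j\Big)^h\le U(2+S)^h=Ue^{O(\ell^3)}.$$

For an integer $1\le L\le S$, call $m\in\{1,\dots,N\}$ *$L$-easy* if $m/N$ lies within $he^{-L}$ of $\sum_i1/x_i$ for some such tuple with $U=e^{L-\ell^4}$. Each tuple accounts for at most $3hNe^{-L}$ values of $m$. So the proportion of $m$ that are $L$-easy for some $L$ is at most $3hS\,e^{-\ell^4+O(\ell^3)}<1$.

Choose $m$ that is not $L$-easy for any $L$. Write $m/N=\sum_i1/x_i$ with at most $h$ terms and all $x_i\mid N$. Put $u_i=\max(\log x_i,\sqrt S)$.

Let $L\in[\sqrt S,S/e]$ be real. The terms with $x_i>e^{\lfloor L\rfloor}$ total at most $he^{-\lfloor L\rfloor}$. Since $m$ is not $\lfloor L\rfloor$-easy, (6) gives
$$\sum_{u_i\le L}f(u_i)\ge\sum_{x_i\le e^{\lfloor L\rfloor}}\log\operatorname{rk}(x_i)\ge L-1-\ell^4=(1-o(1))L,$$
uniformly in $L$.

Multiply by $f'(L)/f(L)^2$ and integrate over $[\sqrt S,S/e]$. Each index $i$ contributes at most 1 on the left, because $f(u_i)\int_{u_i}^{S/e}f'/f^2\le1$. Therefore
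$$h\ge(1-o(1))\int_{\sqrt S}^{S/e}\frac{Lf'(L)}{f(L)^2}\,dL=(1-o(1))\,\ell\int_1^{\ell/2}\frac{v+C-1}{(v+C)^2}\,dv=(1-o(1))\,\ell\log\ell .$$
Since $\ell=\log\log N$, this completes the proof of Theorem 2. ∎

## References

1. T. F. Bloom, *Erdős Problems*, erdosproblems.com.
2. T. F. Bloom and W. van Doorn, *Optimal bounds for the length and number of unit fraction representations*, arXiv:2611.33241 (2026).
3. B. Chor and O. Goldreich, *Unbiased bits from sources of weak randomness and probabilistic communication complexity*, SIAM J. Comput. 17 (1988).
4. C. Elsholtz, *Egyptian fractions with odd denominators*, arXiv:1606.02117 (2016).
5. P. Erdős, *On a Diophantine equation* (in Hungarian), Mat. Lapok 1 (1950).
6. P. Erdős and R. L. Graham, *Old and New Problems and Results in Combinatorial Number Theory*, Monogr. Enseign. Math. 28 (1980).
7. R. Impagliazzo, L. A. Levin and M. Luby, *Pseudo-random generation from one-way functions*, Proc. 21st STOC (1989).
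8. R. Kaufman, *On Hausdorff dimension of projections*, Mathematika 15 (1968).
9. S. V. Konyagin, *Double exponential lower bound for the number of representations of unity by Egyptian fractions*, Math. Notes 95 (2014).
10. K. Marton, *A simple proof of the blowing-up lemma*, IEEE Trans. Inform. Theory 32 (1986).
11. G. Tenenbaum and H. Yokota, *Length and denominators of Egyptian fractions, III*, J. Number Theory 35 (1990).
12. M. D. Vose, *Egyptian fractions*, Bull. London Math. Soc. 17 (1985).
13. *Sums of distinct divisors of factorials*, arXiv:2609.10902 (2026).
14. *On a problem due to Erdős related to practical numbers*, arXiv:2612.01830 (2026).
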